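\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The Nagell-Ljunggren equation with a perfect power base]{The Nagell-Ljunggren equation with a composite exponent or a perfect power base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bennett and Levin showed that the exponent $n$ in a solution of $\frac{x^n-1}{x-1}=y^q$ has at most three prime factors. We prove that, outside a finite and effectively computable set of solutions, $n$ is prime, $x$ is not a perfect power, and $n$ is determined by $x$ and $q$. Consequently $\frac{x^n-1}{x^m-1}=y^q$ has only finitely many solutions in all five variables with $|x|>1$ and $n>m\geq 2$. We also show that $n$ has at most two prime factors in every solution of the first equation.
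\end{abstract}

\maketitle

\section{Introduction}

Write $R_n(x)=(x^n-1)/(x-1)$. The {\it Nagell-Ljunggren equation}
\begin{equation}\label{NL}
R_n(x)=y^q, \quad \text{in integers $|x|>1$, $|y|>1$, $n>2$, $q\geq 2$,}
\end{equation}
asks which repunits are perfect powers; its history is surveyed in \cite{BuMi}. It is conjectured that
\begin{equation}\label{sols}
R_5(3)=11^2,\qquad R_4(7)=20^2,\qquad R_3(18)=R_3(-19)=7^3 \tag{$\mathcal{NL}$}
\end{equation}
are the only solutions, but even finiteness is open. We use the following restrictions, which are due to several authors and are collected in \cite[Proposition 1]{BL}.

\begin{proposition}\label{summ}
In a solution of \eqref{NL} with $q$ prime, other than those in \eqref{sols}, $q$ is odd, every prime factor of $n$ is at least $5$, and $|x|\geq\max\{10^4,2q+1\}$.
\end{proposition}

Three kinds of extra structure have been studied. The first is a composite exponent. Let $\Omega(n)$ count the prime factors of $n$ with multiplicity. Bugeaud and Mih\u{a}ilescu \cite{BM} proved that $\Omega(n)\leq4$ when $x>1$, and Bennett and Levin \cite[Theorem 2]{BL} that $\Omega(n)\leq 3$ always. The second is a base $x=z^m$ with $z>1$. There are no solutions for $m=2$ \cite{Benn,BMRS} and finitely many for $m=3$ \cite{HKM}. For a fixed larger prime $m$, Hirata-Kohno and Shorey \cite{HS} obtained finiteness when $q>2(m-1)(2m-3)$. The third is a pair of solutions with the same $x$ and $q$. The two exponents are then incongruent modulo $q$ \cite{Benn}, and $|x|$ is bounded in terms of them and $q$ \cite[Theorem 3]{BL}.

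Our main result gives finiteness in all three situations, with no parameter held fixed.

\begin{theorem}\label{main}
There is an effectively computable absolute constant $C$ such that every solution of \eqref{NL} with $\max\{|x|,|y|,n,q\}>C$ has the following properties.
\begin{itemize}
\item[(i)] The exponent $n$ is prime.
\item[(ii)] The base $x$ is not of the form $z^m$ with $z\in\Z$ and $m\geq2$.
\item[(iii)] $R_r(x)$ is not a $q$th power for any $r\geq2$ other than $n$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
The equation
$$
\frac{x^n-1}{x^m-1}=y^q,\quad\text{in integers $|x|>1$, $n>m\geq2$, $q\geq2$ and $y\in\Q$,}
$$
has only finitely many solutions, and they can be effectively bounded.
\end{corollary}

Two such solutions are $(2^6-1)/(2^3-1)=3^2$ and $(3^5-1)/(3^2-1)=(11/2)^2$. We have not computed $C$, and we cannot prove finiteness in the remaining case of \eqref{NL}, where $n$ is prime and $x$ is not a perfect power. One part of the argument is explicit, however, and gives the following.

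\begin{theorem}\label{omega}
Every solution of \eqref{NL} satisfies $\Omega(n)\leq2$.
\end{theorem}

These statements rest on three results. The first is a bound of Runge type which, unlike that of \cite[Theorem 3]{BL}, does not depend on the degree of the polynomial.

\begin{theorem}\label{runge}
For each $k\geq1$ there is an effectively computable $C(k)$ with the following property. Let $q$ be prime, let $|x|>1$ and $0<n_1<\dots<n_k$ be integers, and let $a_1,\dots,a_k$ be integers not divisible by $q$. If
$$
\prod_{i=1}^k(1-x^{-n_i})^{a_i}
$$
is the $q$th power of a rational number, then $|x|^{n_1}\leq q^{C(k)}$.
\end{theorem}

\begin{theorem}\label{cyclo}
Let $p\geq5$ and $q\geq3$ be primes, and suppose that $R_p(X)=p^ey^q$ with integers $|X|>1$, $y$ and $e\in\{0,1\}$. If $q\neq p$, then
$$
|X|<\max\{10^4,2q\}^{5p}.
$$
If $q=p$, then $\log|X|\ll p\log p$.
\end{theorem}

\begin{theorem}\label{power}
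Let $q$ be an odd prime, and suppose that $R_n(z^m)=y^q$ with integers $|z|>1$, $y$, $m\geq1$ and $n\geq3$. Then $q\ll(\log|z|)^{14}$, and $m$ and $n$ are effectively bounded in terms of $z$.
\end{theorem}

The implied constants here are absolute, and all constants in this paper are effective.

The idea of applying Runge's method to a product of powers of two repunits comes from \cite{BL}. To remove the dependence on the degree, we treat the different powers of $x$ as independent variables and use Faltings' product theorem \cite{Fa,Ev}. Theorem \ref{cyclo} replaces an exponent of order $p^2$ in a bound of Mih\u{a}ilescu \cite[Theorem 2]{Mih} by one of order $p$. The use of Stickelberger's theorem and binomial series follows that paper and \cite{BHM}. The gain comes from prescribing, at most of the infinite places, which $q$th root occurs. Theorem \ref{power} combines Baker's method with a Wronskian argument in the manner of Dyson \cite{Dy}. Our auxiliary functions owe much to Bombieri \cite{Bo1,Bo2}.

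\section{Preliminaries}

Let $p$ be an odd prime and $X$ an integer with $|X|>1$. Recall that $R_p(X)$ is positive, that its prime factors are at least $p$, and that $\gcd(R_p(X),X-1)$ divides $p$. Moreover $\ord_pR_p(X)$ is $1$ if $X\equiv1\pmod p$, and $0$ otherwise. If $p\mid n$, then $R_n(x)=R_p(x^{n/p})R_{n/p}(x)$, and so
\begin{equation}\label{descent}
R_n(x)=y^q\quad\Longrightarrow\quad R_p(x^{n/p})=p^ey_1^q\ \text{ with } y_1\in\Z,\ e\in\{0,1\}.
\end{equation}

\begin{lemma}\label{known}
Under the hypotheses of Theorem \ref{power}, $q\nmid m(n-1)$. Further, $\max\{m,n\}$ is bounded in terms of $z$, $q$ and $\min\{m,n\}$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{Benn}, an equation $|aU^q-bV^q|=1$ with $a,b\geq1$ has at most one solution in positive integers. Take $a=|z^m|$ and $b=|z^m-1|$. If $q\mid m(n-1)$, both $(1,1)$ and $(|z|^{m(n-1)/q},|y|)$ would be solutions.

By Baker \cite{Ba}, the integer solutions of $f(U)=by^q$ are effectively bounded when $q\geq3$, $b\neq0$ and $f\in\Z[U]$ has at least two simple zeros. For fixed $n$, apply this to $f=R_n$. For fixed $X=z^m$, apply it to $X^jU^q-1=(X-1)y^q$ for $0\leq j<q$.
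\end{proof}

Let $t=(t_1,\dots,t_r)$ and let $\nu$ be a vector of $r$ positive integers. The {\it weight} of the monomial $t^\lambda$ is $\lambda\cdot\nu$, and the weight of a polynomial is the largest weight of its monomials. We put $|\lambda|=\sum\lambda_j$. A function $F$ has {\it $\nu$-order at least $M$} at $P$ if $\partial^\tau F(P)=0$ whenever $\tau\cdot\nu<M$. As $L\to\infty$, the number of monomials of weight at most $L$ is asymptotic to $L^r/(r!\,\nu_1\cdots\nu_r)$. We use Siegel's lemma in its simplest form: $e$ homogeneous linear equations in $f>e$ unknowns, with integer coefficients bounded by $A\geq 1$, have a nonzero integer solution bounded by $(fA)^{e/(f-e)}$.

We need the following form of the product theorem.

\begin{lemma}[Faltings, Evertse]\label{product}
For $r\geq1$ and $0<\eta\leq1$ there is $\Gamma=\Gamma(r,\eta)\geq1$ with the following property. Split $t_1,\dots,t_r$ into $b$ blocks, and let $d_1,\dots,d_b\geq\Gamma$ be integers with $d_h/d_{h+1}\geq\Gamma$. Let $G\in\Z[t]$ be nonzero, of degree at most $d_h$ in the $h$th block, with coefficients bounded by $H$. Suppose that $P\in\Q^r$ and that $\partial^\tau G(P)=0$ whenever $\sum_h|\tau^{(h)}|/d_h<\eta$, where $\tau^{(h)}$ is the $h$th block of $\tau$. Then, for some $h$, there is a nonzero integer polynomial $g$ in the variables of the $h$th block with
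$$
g(P)=0,\qquad \deg g\leq\Gamma,\qquad \log\|g\|_1\leq\Gamma\,(d_1+\log H)/d_h.
$$
\end{lemma}

Here $\|g\|_1$ is the sum of the absolute values of the coefficients. The Corollary to Theorems 1 and 2 of \cite{Ev}, applied to the multihomogenization of $G$, places $P$ in a proper product subvariety $\prod Z_h$. Its degree and the degree of its field of definition are bounded, and $Z_h$ has height $\ll(d_1+\log H)/d_h$. One obtains $g$ by specializing the Chow form of a proper factor and taking the norm to $\Q$. If $b=1$, first adjoin a dummy factor $\mathbb P^1$ of degree $1$ and consider $\{P\}\times\mathbb P^1$.

When the coordinates of $P$ are powers of one integer, the conclusion becomes an approximate linear relation between the exponents.

\begin{lemma}\label{zero}
For $r\geq1$ and $0<\delta\leq1$ there is $c=c(r,\delta)$ with the following property. Let $x$ be an integer with $|x|>1$, let $P$ be $(x^{\nu_j})_j$ or $(x^{-\nu_j})_j$, and suppose that $\eps\nu_j\log|x|\geq1$ for all $j$. Let $L$ be sufficiently large in terms of $\delta$ and $\nu$. Suppose that a nonzero $G\in\Z[t]$ of weight at most $L$, with coefficients bounded by $|x|^{\eps L}$, has $\nu$-order at least $\delta L$ at $P$. Then there is a nonzero $\mu\in\Z^r$ with
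$$
\max_j|\mu_j|\leq c\quad\text{and}\quad|\mu\cdot\nu|\leq c\,\eps\min\{\nu_j:\mu_j\neq0\}.
$$
\end{lemma}

\begin{proof}
Assume that $\nu_1\leq\dots\leq\nu_r$. Put $\rho_0=1$, $\eta_i=\delta/(2\rho_i^r)$ and $\rho_{i+1}=2\rho_i\Gamma(r,\eta_i)$. One of the $r$ intervals $(\rho_i,\rho_{i+1}]$, $0\leq i<r$, contains none of the $r-1$ ratios $\nu_{j+1}/\nu_j$. Fix this $i$, put $\Gamma=\Gamma(r,\eta_i)$, and cut the variables into blocks wherever the ratio exceeds $\rho_{i+1}$.

Let $\omega_h$ be the least weight in the $h$th block and put $d_h=\lceil L/\omega_h\rceil$. Then $d_h/d_{h+1}\geq\Gamma$, and the weights in the $h$th block are at most $\rho_i^r\omega_h\leq2\rho_i^rL/d_h$. Hence $\sum|\tau^{(h)}|/d_h<\eta_i$ implies $\tau\cdot\nu<\delta L$, and Lemma \ref{product} applies. Since $d_1\leq2\eps L\log|x|$, it gives a polynomial $g$ with $\log\|g\|_1\leq3\Gamma\eps\omega_h\log|x|$.

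Let $t^\lambda$ and $t^{\lambda'}$ be the two monomials of $g$ which are largest in absolute value at $P$. From $g(P)=0$ we get $|x|^{|(\lambda-\lambda')\cdot\nu|}\leq\|g\|_1$. Take $\mu=\lambda-\lambda'$.
\end{proof}

Finally, for $a\in\Z$ the denominator of $\binom{a/q}{j}$ divides $q^{j+\ord_q j!}$, and $j+\ord_qj!\leq jq/(q-1)\leq2j$. If $|a|\leq q$, then $|\binom{a/q}{j}|\leq1$.

\section{Proof of Theorem \ref{runge}}

We may assume that $1\leq a_i<q$. By hypothesis, the positive number $W=\prod(1-x^{-n_i})^{a_i/q}$ is rational.

A {\it $(B,\eps)$-model of type $(r,N)$} consists of a vector $\nu$ of $r\leq k$ positive integers and vectors $m_1,\dots,m_k\in\{0,\dots,B\}^r$, having $N$ nonzero entries $m_{ij}$ in all, such that
$$
e_i=n_i-m_i\cdot\nu\quad\text{satisfies}\quad|e_i|\leq\eps n_i\qquad(1\leq i\leq k).
$$

\begin{lemma}\label{model}
There is $\eps=\eps(r,N,B)\in(0,1/2]$, depending also on $k$, such that if $q\leq|x|^{\eps n_1}$, then there is no $(B,\eps)$-model of type $(r,N)$.
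\end{lemma}

The choice $\nu=(n_1,\dots,n_k)$ gives a $(1,0)$-model of type $(k,k)$. So the lemma implies Theorem \ref{runge}, with $C(k)=1/\eps(k,k,1)$.

\begin{proof}
If some $\eps$ works, so does every smaller one. We use lexicographic induction on $(r,N)$. For $N=0$, and in particular for $r=0$, we can take $\eps=1/2$. Now suppose that a model with $N\geq1$ exists, where $q\leq|x|^{\eps n_1}$ and $\eps$ is sufficiently small. No $m_i$ is zero. By induction on $r$, every $\nu_j$ is used by some $m_i$.

Put $\eps_1=\eps(r,N-1,B)$ and $A=2B/\eps_1$. If $m_{ij}\neq0$ and $n_i>A\nu_j$, replacing $m_{ij}$ by $0$ gives a $(B,\eps_1)$-model of type $(r,N-1)$, which is impossible. Therefore
\begin{equation}\label{scale}
n_i\leq A\nu_j\ \text{ whenever }m_{ij}\neq0,\qquad\text{and so}\qquad 2^{|\lambda|}\leq q^{|\lambda|}\leq|x|^{A\eps\lambda\cdot\nu}
\end{equation}
for every multi-index $\lambda$. For the rest of the proof, implied constants depend only on $k$, $A$ and $B$. The integer $L$ is sufficiently large in terms of all the data.

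Put $P=(x^{-\nu_j})_j$ and
$$
z_i(t)=1-x^{-e_i}t^{m_i},\qquad w(t)=\prod_i z_i(t)^{a_i/q}\in\Q[[t]].
$$
Then $z_i(P)=1-x^{-n_i}$ and $w(P)=W$. The coefficient of $t^\lambda$ in $w$ is
$$
\sum_{h_1m_1+\dots+h_km_k=\lambda}\ \prod_i\binom{a_i/q}{h_i}(-x^{-e_i})^{h_i}.
$$
In each term, $\sum h_i\leq|\lambda|$ and $\sum h_i|e_i|\leq2\eps\lambda\cdot\nu$. So this coefficient has denominator dividing $q^{2|\lambda|}x^{\lfloor2\eps\lambda\cdot\nu\rfloor}$ and, by \eqref{scale}, absolute value at most $|x|^{O(\eps\lambda\cdot\nu)}$.

Define $\delta>0$ by $(1+2\delta)^k=3/2$. We seek $U,V\in\Z[t]$ of weight at most $L$, not both zero, such that
$$
F=Uw-V
$$
has no terms of weight less than $(1+2\delta)L$. The ratio of equations to unknowns is at most $3/4+o(1)$. Siegel's lemma therefore gives a solution with coefficients bounded by $|x|^{O(\eps L)}$. Comparing terms of least weight shows that $UV\neq0$.

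We show next that $F$ vanishes to high order at $P$. Substitute $t_j=x^{-\nu_j}(1+s_j)$. On the polydisc $|s_j|\leq1$ we have $|t^\lambda|\leq2^{|\lambda|}|x|^{-\lambda\cdot\nu}$. Summing the series with the help of \eqref{scale} gives
\begin{equation}\label{small}
|F|\leq|x|^{-(1+2\delta)L+O(\eps L)}
\end{equation}
there. By Cauchy's inequality, the coefficient of each $s^\tau$ in $F$ obeys the same bound. On the other hand, $U$ and $V$ lie in $x^{-L}\Z[s]$, and
$$
w=W\prod_i\left(1-\frac{(1+s)^{m_i}-1}{x^{n_i}-1}\right)^{a_i/q}.
$$
By \eqref{scale}, the $h$th power of $(1+s)^{m_i}-1$ contributes to $s^\tau$ only if $hn_i\leq A\,\tau\cdot\nu$. Let $W_0$ be the denominator of $W$. The coefficient of $s^\tau$ in $F$ is then rational, with denominator at most
$$
W_0|x|^Lq^{2|\tau|}\prod_i|x^{n_i}-1|^{A\tau\cdot\nu/n_i}\leq W_0|x|^{L+3kA\,\tau\cdot\nu}.
$$
Comparison with \eqref{small} shows that, for small $\eps$, the function $F$ has $\nu$-order at least $\delta L/(3kA)$ at $P$.

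The function $w$ is not rational. Otherwise $\prod z_i^{a_i}$ would be a $q$th power in $\C[t]$. Putting $t=vP$, we would find that $\prod(1-x^{-n_i}v^{|m_i|})^{a_i}$ is a $q$th power in $\C[v]$. Write $n_k/|m_k|=b/c$ in lowest terms. A factor that shares a zero with the $k$th has $n_i/|m_i|=b/c$, as we see by taking absolute values, and so equals $1-(v^c/x^b)^{n_i/b}$. Hence a point at which $v^c/x^b$ is a primitive $(n_k/b)$th root of unity is a zero of the product of multiplicity exactly $a_k$. This is impossible, since $q\nmid a_k$.

Consequently $\partial_j(V/Uw)\neq0$ for some $j$, and
\begin{align*}
G&=qz_1\cdots z_k\left(U\partial_jV-V\partial_jU-UV\,\partial_jw/w\right)\\
&=qz_1\cdots z_k\left(F\partial_jU-U\partial_jF+UF\,\partial_jw/w\right)
\end{align*}
is nonzero. By the first expression, $G$ is a polynomial of weight at most $3L$. After we clear a denominator independent of $L$, its coefficients are integers bounded by $|x|^{O(\eps L)}$. By the second expression, it has $\nu$-order at least $\delta L/(4kA)$ at $P$. In view of \eqref{scale}, Lemma \ref{zero} applies with a constant multiple of $\eps$. It gives a nonzero $\mu\in\Z^r$, with support $S$, such that
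$$
\max|\mu_j|\ll1,\qquad|\mu\cdot\nu|\ll\eps\min_{j\in S}\nu_j.
$$

We use this relation to remove a variable. As long as $\mu$ has entries of both signs, choose a largest entry $\mu_i$ and a smallest entry $\mu_j$. If $\nu_i\geq\nu_j$, replace $\nu_i$ by $\nu_i-\nu_j$ and $\mu_j$ by $\mu_i+\mu_j$. Otherwise do the same with $i$ and $j$ interchanged. This step preserves $\mu\cdot\nu$, keeps $\mu$ nonzero and $\nu$ nonnegative, and involves only indices in $S$. It replaces an extreme entry of $\mu$ by a number strictly between the two extremes, so the process stops after $O(1)$ steps.

Let $\nu'$ be the final vector. Each original $\nu_l$ with $l\in S$ is a combination of the $\nu'_j$, $j\in S$, with nonnegative integer coefficients $O(1)$. The nonzero entries of the final $\mu$ have one sign, so some $j\in S$ has $\nu_j'\leq|\mu\cdot\nu|$. Discard this entry of $\nu'$, together with any zero entries. This changes each $\nu_l$ by $O(\eps\nu_l)$, and hence each $m_i\cdot\nu$ by $O(\eps n_i)$. We obtain an $(O(1),O(\eps))$-model with fewer than $r$ variables. For small $\eps$ this contradicts the induction hypothesis.
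\end{proof}

\section{Proof of Theorem \ref{cyclo}}

Let $\zeta=e^{2\pi i/p}$ and $K=\Q(\zeta)$. Let $\mathcal G$ be the Galois group of $K$, with elements $\sigma_c:\zeta\mapsto\zeta^c$. The conjugates of $X-\zeta$ are pairwise coprime away from $1-\zeta$, so $(X-\zeta)=(1-\zeta)^e\mathfrak a^q$ for an ideal $\mathfrak a$.

Call $\theta=\sum\theta_c\sigma_c\in\Z[\mathcal G]$ {\it odd} if $\theta_{-c}=-\theta_c$ for all $c$. For odd $\theta$ put
$$
f_\theta(t)=\prod_c(1-\zeta^ct)^{\theta_c/q}\in K[[t]],
$$
so that $f_\theta(1/X)^q=(X-\zeta)^\theta$. If $\theta$ is odd and $\mathfrak a^\theta=(g)$ is principal, then $(X-\zeta)^{2\theta}(\bar g/g)^q$ is a unit all of whose conjugates have modulus $1$. It is therefore a root of unity. As $q$ is odd,
\begin{equation}\label{principal}
\theta\text{ odd},\ \mathfrak a^\theta\text{ principal}\quad\Longrightarrow\quad(X-\zeta)^\theta\in\langle\zeta\rangle K^{\times q}.
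\end{equation}

\begin{lemma}\label{det}
Let $\theta$ be odd and not divisible by $q$, and let $\gamma\in K$ satisfy $\gamma^q=(X-\zeta)^\theta$. Suppose that $\sigma\gamma=f_{\sigma\theta}(1/X)$ for at least $\beta(p-1)$ elements $\sigma\in\mathcal G$. Then, for every integer $j\geq p$ and for $L=p-3+\lceil(j-p+3)/q\rceil$,
\begin{equation}\label{detineq}
(\beta j-L)\log|X|\leq\frac{q}{q-1}\cdot\frac{j(j-1)}2\log q+\frac{(j+1)p}{2}\log2.
\end{equation}
\end{lemma}

\begin{proof}
Let $2D$ be the number of $c$ with $q\nmid\theta_c$, so that $1\leq D\leq(p-1)/2$. Consider the smooth projective curve
$$
w^q=\prod_c(1-\zeta^ct)^{\theta_c}.
$$
It is totally ramified over $2D$ values of $t$ and unramified elsewhere, so its genus is $g_0=(q-1)(D-1)$. It contains the points $Q=(0,1)$ and $P=(1/X,\gamma)$.

For $0<l<q$ put $w_l=w^l\prod_c(1-\zeta^ct)^{-\lfloor l\theta_c/q\rfloor}$. The expansion of $w_l$ at $Q$ is $\prod_c(1-\zeta^ct)^{\{l\theta_c/q\}}$, and these fractional parts add up to $D$ because $\theta$ is odd. Consider the functions whose poles lie above $t=\infty$ and have order at most $L$. Decomposing under the automorphisms $w\mapsto e^{2\pi ih/q}w$, we see that this space has the basis
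$$
t^i\quad(0\leq i\leq L),\qquad t^iw_l\quad(0\leq i\leq L-D,\ 0<l<q).
$$
Since $qL-j\geq(q-1)(p-3)\geq2g_0$, the Riemann-Roch theorem shows that the first $j$ Taylor coefficients at $Q$ and the value at $P$ are independent linear forms on this space. So there are $j+1$ basis functions $\phi=\sum\phi_ht^h$ whose columns $(\phi_0,\dots,\phi_{j-1},\phi(P))$ have a nonzero determinant $\Delta\in K$.

The numbers $q^{h+\ord_qh!}\phi_h$ are algebraic integers. So is $X^L\phi(P)$, as we see from its $q$th power. Hence $X^Lq^E\Delta$ is integral for an integer $E\leq\frac q{q-1}\cdot\frac{j(j-1)}2$.

Each conjugate series $\sum\sigma(\phi_h)t^h$ is bounded by $2^D$ on the unit disc. Thus $\sum_h|\sigma\phi_h|^2\leq4^D$, and also $|\sigma\phi(P)|\leq2^D$. Every column of $\sigma\Delta$ therefore has length at most $2^{p/2}$, and $|\sigma\Delta|\leq2^{(j+1)p/2}$ by Hadamard's inequality.

If $\sigma\gamma=f_{\sigma\theta}(1/X)$, then $\sigma\phi(P)=\sum_h\sigma(\phi_h)X^{-h}$. Row operations replace this entry by $X^{-j}\sum_{h\geq j}\sigma(\phi_h)X^{j-h}$. After we remove the factor $X^{-j}$, the Cauchy-Schwarz inequality shows that each column still has length at most $2^{p/2}$. For these $\sigma$, then, $|\sigma\Delta|\leq|X|^{-j}2^{(j+1)p/2}$. The norm of $X^Lq^E\Delta$ has absolute value at least $1$, and \eqref{detineq} follows.
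\end{proof}

Suppose first that $q\neq p$. By Stickelberger's theorem \cite[\S6.2]{Wa}, the elements $\psi_a=\sum_{c=1}^{p-1}\lfloor ac/p\rfloor\sigma_c^{-1}$, $p\nmid a$, annihilate the class group of $K$. For $p\geq7$ put $\psi=\psi_4-\psi_3-\psi_2$. The coefficient of $\sigma_c^{-1}$ in $\psi$ is $1$ for $p/4<c<p/3$, is $-1$ for $2p/3<c<3p/4$, and is $0$ otherwise. The number of nonzero coefficients is positive and at most $(p+5)/6\leq(p-1)/3$. For $p=5$ put $\psi=\psi_3-2\psi_2=\sigma_2^{-1}-\sigma_3^{-1}$. In both cases $\psi$ is odd and nonzero modulo $q$. The proportion of its coefficients that vanish is at least $\beta$, where $\beta=2/3$ for $p\geq7$ and $\beta=1/2$ for $p=5$.

Consider the odd $\theta$ for which $(X-\zeta)^\theta$ has a $q$th root $\gamma_\theta$ in $K$. They form an ideal of $\Z[\mathcal G]$, which contains $\psi$ by \eqref{principal}. Let $M$ be its image in $\F_q[\mathcal G]$. The root $\gamma_\theta$ is unique, so it is multiplicative in $\theta$ and satisfies $\sigma\gamma_\theta=\gamma_{\sigma\theta}$. Define $\xi(\theta)\in\F_q$ by
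$$
\gamma_\theta=e^{2\pi i\xi(\theta)/q}f_\theta(1/X).
$$
The map $\xi$ is additive and vanishes when $q\mid\theta$. Thus
$$
\Xi:M\to\F_q[\mathcal G],\qquad\Xi(\theta)=\sum_{\sigma\in\mathcal G}\xi(\sigma\theta)\sigma^{-1},
$$
is a well-defined homomorphism of $\F_q[\mathcal G]$-modules.

Every ideal of $\F_q[\mathcal G]\cong\F_q[T]/(T^{p-1}-1)$ is the annihilator of its annihilator, so $\Xi(M)\subseteq M$. Since $M$ is finite, either $\Xi$ has a nonzero kernel or $\Xi(M)=M$. In either case there is a nonzero $\theta\in M$ with $\Xi(\theta)\in\{0,\psi\}$. A lift of this $\theta$ satisfies the hypothesis of Lemma \ref{det} with the value of $\beta$ above. We take $j=3p-1$.

If $p\geq7$, then $\beta j-L\geq p(1-2/q)$, and \eqref{detineq} gives
$$
\frac{\log|X|}{p}\leq\frac q{q-2}\left(\frac{4.5\,q}{q-1}\log q+1.04\right).
$$
The right side is less than $35<5\log10^4$ for $q\leq31$. It is less than $4.9\log q+1.1<5\log(2q)$ for $q\geq37$. If $p=5$, then \eqref{detineq} gives
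$$
\left(5-\lceil12/q\rceil\right)\log|X|\leq\frac{91q}{q-1}\log q+26.
$$
So $\log|X|<177<25\log10^4$ for $q\leq11$, and $\log|X|<24.7\log q+6.5<25\log(2q)$ for $q\geq13$. This proves the theorem when $q\neq p$.

Now let $q=p$. By Baker's theorem \cite{Ba} we may assume that $p\geq29$. The relative class number satisfies $h_p^-\leq2p(p/24)^{(p-1)/4}<p^{(p-1)/4}$; see \cite{Me}. The odd elements modulo $p$ form a space of dimension $(p-1)/2$, and $\theta\mapsto[\mathfrak a^\theta]$ maps it to the $p$-torsion of the minus class group. By \eqref{principal}, there are $d\geq(p-1)/4-1$ odd elements $\vartheta_1,\dots,\vartheta_d$, independent modulo $p$, with $(X-\zeta)^{\vartheta_i}=\gamma_i^p$ and $\gamma_i\in K$.

Take $\theta=\sum b_i\vartheta_i$ and $\gamma=\prod\gamma_i^{b_i}$. Each condition $\sigma\gamma=f_{\sigma\theta}(1/X)$ is a homogeneous linear congruence modulo $p$ in the $b_i$, and complex conjugate $\sigma$ give the same condition. We can therefore satisfy it for $2(d-1)\geq(p-1)/3$ elements $\sigma$, with $p\nmid\theta$. Lemma \ref{det} with $\beta=1/3$, $j=6p$ and $L=p+3$ gives $\log|X|\ll p\log p$. \qed

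\section{Proof of Theorem \ref{power}}

We bound $q$ first. By Lemma \ref{known} we can write $m(n-1)=qk+a$ with $0<a<q$. Put
$$
W=|y|/|z|^k,\qquad v_0=\log|z|,\qquad w_0=\log(1-z^{-m}),\qquad\rho=(1-z^{-mn})^{1/q}.
$$
Our equation becomes
\begin{equation}\label{W}
W=e^{(av_0-w_0)/q}\rho.
\end{equation}
The logarithmic height of $W$ is at most $mnv_0/q$, and $mnv_0/q\geq\log|y|\geq\log2$.

Let $\Lambda\neq0$ be a linear form in the logarithms of at most three positive rationals $\alpha_i$, with integer coefficients bounded by $q$. By \cite{BW}, $-\log|\Lambda|\leq c_0\log q\prod\max\{1,h(\alpha_i)\}$ with $c_0$ absolute. The forms $q\log W-av_0+w_0$ and $q\log W-av_0$ are nonzero and have sizes $O(|z|^{-mn})$ and $O(|z|^{-m})$ respectively. Hence
\begin{equation}\label{mn}
m\gg\frac q{v_0^2\log q},\qquad n\gg\frac q{v_0\log q}.
\end{equation}

Put $u=\lfloor q^{1/14}\rfloor$ and suppose that $u/v_0$ exceeds a large absolute constant. Then $(v_0+\log q)/u$ is as small as we please, and $m,n\geq u^{11}$ by \eqref{mn}. Set
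$$
J=\lfloor n/u^4\rfloor,\qquad I=mJ,\qquad S=100u^3,\qquad E=u^3I(v_0+\log q).
$$
Then $u^4I\leq mn\leq2u^4I$, and $E/(u^4I)$ is small. For $0\leq i<I$, $1\leq j\leq J$ and $0\leq l<u^9$ write
$$
\alpha=i+la/q\in[0,2I],\qquad\beta=j-l/q\in(0,J].
$$
Consider the $u^8IJ$ equations
\begin{equation}\label{siegel}
\sum_{i,j,l}c_{ijl}\binom{q\alpha}{\sigma}\binom{q\beta}{\tau}=0\qquad(0\leq\sigma<u^4I,\ 0\leq\tau<u^4J)
\end{equation}
in $u^9IJ$ unknowns. We have $\binom N\sigma\leq(eN/M)^M$ for $\sigma\leq M\leq N$, so the coefficients are at most $q^{2u^4I}$. Siegel's lemma gives a nonzero integer solution with $|c_{ijl}|\leq e^{O(E)}$.

For $\sigma<u^3I$, $\tau<u^3J$ and $1\leq s\leq S$, put
$$
\Phi=\sum_{i,j,l}c_{ijl}\binom{q\alpha}{\sigma}\binom{q\beta}{\tau}\rho^{ls}e^{s(\alpha v_0+\beta w_0)}.
$$
We claim that $\Phi=0$. By \eqref{W}, $\rho^le^{\alpha v_0+\beta w_0}=|z|^i(1-z^{-m})^jW^l$. Since $ku^9\leq I$, the number $\Phi$ is rational with denominator at most $|z|^{2SI}=e^{O(E)}$.

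The binomial coefficients and exponentials in $\Phi$ are at most $e^{O(E)}$. Replace $\rho^{ls}$ by $1$; as $ls\leq q$, the error is at most $|z|^{-mn}$. Next replace $e^{s\alpha v_0}$ and $e^{s\beta w_0}$ by the first $N_1=\lceil u^4I/2\rceil$ and $N_2=\lceil u^4J/2\rceil$ terms of their Taylor series. The resulting sum vanishes by \eqref{siegel}. Truncating $e^v$ after $N$ terms makes an error of at most $e^{|v|}(e|v|/N)^N$. Here $e|s\alpha v_0|/N_1\leq1/2$ and $e|s\beta w_0|/N_2\leq|z|^{-m}$. Therefore $|\Phi|\leq2^{-u^4I/2}e^{O(E)}$, and the claim follows.

For each $l$, write $\sum_{i,j}c_{ijl}e^{\alpha v+\beta w}$ as a sum of products $\phi_h(v)\psi_h(w)$, using a rank decomposition of the matrix $(c_{ijl})_{i,j}$. Let $N$ be the total number of products, so that $1\leq N\leq u^9J$, and let $l(h)$ be the value of $l$ belonging to the $h$th. Distinct $l$ give distinct classes modulo $1$, both for $\alpha$ and for $\beta$. So the $\phi_h$ are linearly independent, and so are the $\psi_h$. The claim says that
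\begin{equation}\label{jets}
\sum_{h=1}^N\rho^{l(h)s}\phi_h^{(\sigma)}(sv_0)\,\psi_h^{(\tau)}(sw_0)=0\qquad(\sigma<u^3I,\ \tau<u^3J,\ 1\leq s\leq S).
\end{equation}

The Wronskian of the $\phi_h$ is an exponential times a nonzero polynomial in $e^v$ of degree less than $NI$. It has fewer than $NI$ real zeros, counted with multiplicity. Likewise the Wronskian of the $\psi_h$ has fewer than $NJ$. So for some $s\leq S$ their orders at $sv_0$ and $sw_0$ are at most $2NI/S$ and $2NJ/S$ respectively. Recall that if the functions in a space of dimension $N$ vanish at a point to the orders $o_1<\dots<o_N$, then the Wronskian vanishes there to order $\sum(o_h-h+1)$.

Let $r$ be the dimension of the space of combinations of the $\phi_h$ that vanish to order at least $u^3I$ at $sv_0$. Then $r(u^3I-N)\leq2NI/S$. Since $N\leq u^3I/2$, this gives
$$
r\leq\frac N{25u^6}\leq\min\{N/2,\,u^3J/2\}.
$$
By \eqref{jets}, the matrix $(\psi_h^{(\tau)}(sw_0))$ with $\tau<u^3J$ has rank at most $r$. So $N-r$ independent combinations of the $\psi_h$ vanish to order at least $u^3J$ at $sw_0$. The Wronskian of the $\psi_h$ then vanishes there to order at least
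$$
(N-r)(u^3J-r)\geq Nu^3J/4>2NJ/S.
$$
This contradiction proves that $q\ll(\log|z|)^{14}$.

\medskip
It remains to bound $m$ and $n$. From now on, constants may depend on $z$ and $q$. By Lemma \ref{known}, it is enough to reach a contradiction when $m$ and $n$ are both large. Put $\nu=(m,mn)$, $P=(z^m,z^{mn})$ and
$$
w(t)=\left(\frac{1-t_2}{1-t_1}\right)^{1/q}\in\Q[[t_1,t_2]].
$$
For $0\leq l<q$, the coefficient of $t^\lambda$ in $w^l$ has absolute value at most $1$ and denominator dividing $q^{2|\lambda|}$, where $|\lambda|\leq\lambda\cdot\nu/m$. So for each prime $\ell\mid z$ the series $w$ converges $\ell$-adically at $P$, and $y=\xi_\ell w(P)$ with $\xi_\ell\in\Q_\ell$ and $\xi_\ell^q=1$.

Let $z_0$ be the product of the $\ell^{\ord_\ell z}$ with $\xi_\ell=1$, and write $z_0=|z|^b$. There are finitely many possibilities for $b$. None equals $1/q$, because $z_0$ and $z/z_0$ are coprime. The line $ba_0+(1-b)a_1=1$ therefore crosses the ellipse $a_0^2+(q-1)a_1^2=q$ transversally at $(1,1)$. We can thus fix $a_0,a_1>0$ and $0<\delta<1$ with
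$$
a_0^2+(q-1)a_1^2<q,\qquad ba_0+(1-b)a_1=1+3\delta.
$$

Let $L$ be sufficiently large in terms of all the data. We seek a nonzero $F(t,Y)=\sum_{l<q}A_l(t)Y^l$, with $A_l\in\Z[t]$ of weight at most $L$, satisfying two conditions. First, $F(t,w(t))$ has no terms of weight less than $a_0L$. Second, the $q-1$ series $A_lw^l-A_0$ have no terms of weight less than $a_1L$; the same is then true of $F(t,\xi w(t))$ for every $q$th root of unity $\xi\neq1$. The ratio of equations to unknowns tends to $(a_0^2+(q-1)a_1^2)/q<1$. So there is a solution with coefficients bounded by $|z|^{O(L/m)}$.

Let $F_\tau$ be the coefficient of $s^\tau$ in the formal series
$$
F\left(P+s,\ y\Big(1-\frac{s_2}{1-z^{mn}}\Big)^{1/q}\Big(1-\frac{s_1}{1-z^m}\Big)^{-1/q}\right),
$$
and suppose that $\tau\cdot\nu\leq\delta L$. Then $N_\tau=q^{2|\tau|}(1-z^m)^{\tau_1}(1-z^{mn})^{\tau_2}F_\tau$ is an integer, and $|N_\tau|\leq|z|^{(1+\delta)L+O(L/m)}$. For $\ell\mid z$, the number $F_\tau$ is also the $\ell$-adic value at $P$ of $\frac1{\tau!}\partial^\tau\big(F(t,\xi_\ell w(t))\big)$. Hence
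$$
\ord_\ell N_\tau\geq\big((1-2/m)a_i-\delta\big)L\ord_\ell z,
$$
where $i=0$ if $\xi_\ell=1$, and $i=1$ otherwise. If $N_\tau\neq0$, it follows that $|N_\tau|\geq|z|^{(1+2\delta)L-O(L/m)}$. For large $m$, then, all these $F_\tau$ vanish.

Now put
$$
G=(1-t_1)^{q-1}\prod_{\xi^q=1}F(t,\xi w(t))\in\Z[t].
$$
This polynomial is nonzero, since $w$ has degree $q$ over $\C(t)$. It has weight at most $2qL$, coefficients bounded by $|z|^{O(L/m)}$, and $\nu$-order at least $\delta L$ at $P$. Apply Lemma \ref{zero} with $\eps$ a constant multiple of $1/m$. We obtain a bounded nonzero $(\mu_1,\mu_2)$ with $|\mu_1m+\mu_2mn|\ll\nu_j/m$ whenever $\mu_j\neq0$. If $\mu_2=0$, this says that $m\ll1$. If $\mu_2\neq0$ and $n$ is large, it says that $mn\ll n$. Both are false for large $m$. \qed

\section{Proofs of Theorem \ref{main}, Corollary \ref{cor} and Theorem \ref{omega}}

In all three proofs we may replace $q$ by one of its prime factors, since bounds for $|x|$ and $n$ imply bounds for the other variables. In the two theorems we may also set aside the solutions \eqref{sols}, so that Proposition \ref{summ} applies.

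\begin{proof}[Proof of Theorem \ref{main}]
Suppose that one of (i), (ii) and (iii) fails. Write $x=z^m$, with $m\geq2$ if (ii) fails and $m=1$ otherwise. It is enough to prove that
\begin{equation}\label{goal}
\log|z|\ll\log q.
\end{equation}
Indeed, Theorem \ref{power} then gives $q\ll(\log q)^{14}$. So $q$ and $z$ are bounded, and the same theorem bounds $m$ and $n$.

If (iii) fails, then
$$
R_r(x)^{n-1}R_n(x)^{1-r}=(1-x^{-r})^{n-1}(1-x^{-n})^{1-r}(1-x^{-1})^{r-n}
$$
is a $q$th power, and $q\nmid n-1$ by Lemma \ref{known}. Delete any factor whose exponent is divisible by $q$. Theorem \ref{runge} with $k\leq3$ now gives \eqref{goal}.

Suppose next that (i) or (ii) fails, and let $p\geq5$ be the least prime factor of $n$. By \eqref{descent} and Theorem \ref{cyclo} with $X=z^{mn/p}$,
$$
\frac{mn}p\log|z|\ll p\log q.
$$
This gives \eqref{goal} if $mn\geq p^2$. Otherwise $n=p$ and $2\leq m<p$. In that case $R_p(x)=R_p(z)T$, where $T=R_m(z^p)/R_m(z)$ is an integer. A prime dividing both $R_p(z)$ and $T$ divides $z^p-1$ and $R_m(z^p)$, and hence divides $m$. But the prime factors of $R_p(z)$ are at least $p>m$. So the two factors are coprime, and $R_p(z)$ is a $q$th power. Therefore
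$$
R_p(z^m)R_p(z)^{-m}=(1-z^{-mp})(1-z^{-p})^{-m}(1-z^{-m})^{-1}(1-z^{-1})^m
$$
is a $q$th power. The numbers $1$, $m$, $p$ and $mp$ are distinct, and Theorem \ref{runge} with $k\leq4$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $d=\gcd(m,n)$, $X=x^d$, $r=m/d$ and $s=n/d$. The integers $R_r(X)$ and $R_s(X)$ are coprime, and their quotient is a $q$th power. One of them is positive, since $r$ or $s$ is odd. Hence both are $q$th powers.

If $s=2$, the equation reads $x^m+1=y^q$, and $(x,m)=(2,3)$ by Mih\u{a}ilescu's solution of Catalan's problem \cite{Mih2}. If $s\geq3$, we have a solution of \eqref{NL} with base $X$ and exponent $s$. It violates (iii) if $r\geq2$. It violates (ii) if $r=1$, since then $d=m\geq2$. So $X$ and $s$ are bounded, and therefore so are $x$, $m$ and $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{omega}]
Since $\Omega(n)\leq3$ by \cite[Theorem 2]{BL}, we need only exclude $n=p_1p_2p_3$ with primes $5\leq p_1\leq p_2\leq p_3$. For $p\in\{p_1,p_2\}$ we have $n/p\geq5p$, and Proposition \ref{summ} gives
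$$
|x^{n/p}|\geq\max\{10^4,2q\}^{5p}.
$$
By \eqref{descent} and Theorem \ref{cyclo}, this forces $p_1=p_2=q$. Thus $R_q(x^{n/q})=q^ey_1^q$, where $q$ divides $n/q$. Lemma \ref{known} rules out $e=0$. So $x^{n/q}\equiv1\pmod q$, and since $\gcd(n,q-1)=1$ we have $x\equiv1\pmod q$. Then
$$
q\ord_qy=\ord_qR_n(x)=\ord_qn\in\{2,3\},
$$
which is impossible because $q\geq5$.
\end{proof}

\end{document}
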